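\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}{Fact}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}

\title{Shortest $k$-Disjoint Paths in Directed Graphs\\ via One Extra Unit of Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
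\maketitle

\begin{abstract}
The shortest $k$-disjoint path problem asks for vertex-disjoint paths of minimum total length between $k$ given pairs of vertices. In undirected graphs it was recently shown to be polynomial for fixed $k$. In directed graphs it is NP-hard to find any solution for $k=2$. The known way around this hardness lets two paths share a vertex, but gives no control over length.

We show that this one extra unit of capacity is enough to attain the optimal length in every digraph. For polynomially bounded integer lengths, we give a deterministic algorithm with running time $2^{\poly(k,\log n)}$. It finds $k$ paths that use each vertex at most twice and are in total no longer than the shortest disjoint solution. The running time is quasi-polynomial for up to polylogarithmically many pairs. The same holds for arbitrary vertex or arc capacities, each exceeded by at most one. The excess cannot be removed unless NP has quasi-polynomial algorithms.

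The proof rests on a dichotomy. In any region of the graph, either an optimal solution can be split evenly by a cut that it crosses few times, or most of it can be bypassed through a small subgraph that realises every pairing. Near that subgraph the pairing stops mattering, and two minimum-cost flows replace the solution.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{The shortest $k$-disjoint path problem}
An instance of the $k$-Disjoint Path Problem ($k$-DPP) consists of a graph and terminal pairs $(s_1,t_1),\dots,(s_k,t_k)$. A solution joins each $s_i$ to $t_i$ by a path, no two paths sharing a vertex. In the \emph{shortest} $k$-DPP the arcs have lengths and the total length is to be minimised.

We study directed graphs, and allow each vertex $v$ an integer capacity $c(v)\ge1$. A choice of $k$ paths is \emph{feasible} if each $v$ lies on at most $c(v)$ of them, so $c\equiv1$ is the disjoint case. We write $\OPT$ for the least total length of a feasible choice. There are two questions:
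\begin{enumerate}
\item By how much must an efficient algorithm exceed the capacities?
\item How long must its paths then be, compared with $\OPT$?
\end{enumerate}

\subsection{Finding directed disjoint paths: Historical overview}
For fixed $k$, the $k$-DPP is polynomial in undirected graphs \cite{RS}, acyclic digraphs \cite{FHW}, planar digraphs \cite{Sch} and digraphs of bounded directed treewidth \cite{JRST}. In general digraphs it is NP-complete for $k=2$ \cite{FHW}. Bentert et al.\ \cite{BCH} extended this to every constant capacity $c$ and every $k\ge3c-1$. So some excess over the capacities is unavoidable.

Randomised rounding \cite{RT} gives load $O(\log n/\log\log n)$, and this is essentially best possible for unrestricted $k$ \cite{CGKT}. For fixed $k$, Kawarabayashi, Kobayashi and Kreutzer \cite{KKK} gave a polynomial algorithm that finds paths with load $4$ or reports that disjoint paths do not exist. Giannopoulou, Kawarabayashi, Kreutzer and Kwon \cite{GKKK} lowered the load to $2$. These algorithms send the paths through a large grid-like subgraph, wherever it lies, and do not bound their length.

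\subsection{Shortest $k$-DPP: Related work}
For a long time only special cases of the shortest $k$-DPP were understood. Colin de Verdi\`ere and Schrijver \cite{VS} treated planar graphs with the sources on one face and the sinks on another. Bj\"orklund and Husfeldt \cite{BH} treated two pairs in undirected graphs. Datta, Iyer, Kulkarni and Mukherjee \cite{DIKM} used determinants to solve undirected planar instances with all terminals on one face, and asked about larger classes of graphs.

Zhao and Xiao \cite{ZX} have now solved the problem in all undirected graphs, in time $n^{2^{O(k^2)}}$. Their analysis uses the vital linkage theorem for undirected graphs. In general digraphs with positive lengths, Cao, Qi and Wang \cite{CQW} and Amiri \cite{Ami} solved the case in which every path must be a shortest path on its own. For the shortest $k$-DPP in general digraphs, we know of no earlier algorithm that combines load bounded by an absolute constant with a constant-factor guarantee on length.

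\subsection{Our results and techniques}
One extra unit of capacity answers both questions at once, with no loss in length.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that takes an $n$-vertex digraph with capacities $c$, arc lengths in $\{0,1,\dots,W\}$ and $k$ terminal pairs, runs in time $2^{(k\log (nW))^{O(1)}}$, and either correctly reports that there is no feasible solution or returns $s_i$--$t_i$ paths such that
\begin{enumerate}
\item every vertex $v$ lies on at most $c(v)+1$ of them, and
\item their total length is at most $\OPT$.
\end{enumerate}
\end{theorem}

By \cite{FHW,BCH}, the bound $c(v)+1$ cannot be replaced by $c(v)$, for any constant capacity, unless NP has quasi-polynomial algorithms. The theorem extends to arc capacities and to undirected graphs (Section~\ref{sec:edge}). For arbitrary rational lengths it gives total length $(1+\varepsilon)\OPT$ (Corollary~\ref{cor:eps}). The running time is quasi-polynomial, not polynomial, so for fixed $k$ and no lengths the algorithm of \cite{GKKK} remains faster. Table~\ref{tab:res} compares the results.

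\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}\hline
Instances & Load & Total length & Time\\\hline
Undirected \cite{ZX} & $1$ & $\OPT$ & $n^{2^{O(k^2)}}$\\
Acyclic \cite{FHW} & $1$ & $\OPT$ & $n^{O(k)}$\\
Directed, each path shortest \cite{Ami} & $1$ & $\OPT$ & $n^{O(k^2)}$\\
Directed \cite{GKKK} & $2$ & no guarantee & $n^{f(k)}$\\
\textbf{Directed (Theorem~\ref{thm:main})} & $\mathbf 2$ & $\le\OPT$ & $2^{\poly(k,\log n)}$\\\hline
\end{tabular}
\caption{Results for unit capacities and polynomially bounded lengths.}\label{tab:res}
\end{table}

The proof has four ingredients:
\begin{enumerate}
\item[A.] Cuts defined by tolls, which have short descriptions and are crossed few times (Lemmas~\ref{lem:ball} and~\ref{lem:toll}).
\item[B.] A dichotomy between a balanced cut and a \emph{small} highly linked subgraph (Lemma~\ref{lem:dich}).
\item[C.] A \emph{switchboard} inside that subgraph, which realises any pairing with load two (Lemma~\ref{lem:switch}).
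\item[D.] A \emph{zone} around the switchboard in which the solution is replaced by two flows (Lemmas~\ref{lem:zone} and~\ref{lem:reroute}).
\end{enumerate}

\subsubsection*{Proof Sketch}
After subdividing arcs, length is the number of vertices. Fix an optimal solution and a region $X$ in which it has $N$ vertices.
\begin{enumerate}
\item \textbf{Splitting.} We place marks evenly along the solution and try to join all pairs of marks by paths much shorter than $N$, raising tolls on popular vertices. If this fails, a ball in the tolled metric splits the solution evenly and is crossed few times.
\item \textbf{Bypassing.} If it succeeds, a sample of these paths contains a switchboard of size much less than $N$. Further balls cut out a zone, in which every remaining path has many short connections to the switchboard, followed by many short connections from it. The stretches between these connections make up most of the solution in $X$, and we drop them. The saving pays for the switchboard.
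\item \textbf{Flows.} The paths now only have to reach the switchboard in some order and leave it in some order. These are two single-commodity flows. Rounding them separately is the source of the extra unit of capacity. We never recurse into a zone, so the extra units do not add up.
\item \textbf{Search.} In both cases the size of the solution in each remaining region drops by a constant factor. A dynamic program of depth $O(\log kn)$ tries all short descriptions.
\end{enumerate}

\subsubsection*{Main Technical Contribution}
The new steps are the dichotomy and the zone, summarised in the Splitting Lemma~\ref{lem:split}. They turn high directed connectivity into a saving in length, and confine the overload to a set that the algorithm can find.

Several tools are borrowed. Exponential tolls come from \cite{AAFPW,GK}, and balls of random radius from \cite{Bar}. Dynamic programming over rarely crossed cuts follows \cite{Aro}, and is used for disjoint paths in \cite{Ami,ZX}. Routing through a bramble of congestion two is due to Edwards, Muzi and Wollan \cite{EMW}; see also \cite{CCLS}. Campos, Lopes, Nogueira and Sau \cite{CLNS} proved that polynomial directed treewidth forces such a bramble. Lemma~\ref{lem:switch} is a variant of their theorem in which the structure stays tied to a given set of marks. We prove it directly, using a path construction from \cite{Reed,KK} and the distinction between sparse and dense linkages from \cite{RW,MPRS}.

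\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:tolls} introduces tolls. Section~\ref{sec:dich} proves the dichotomy, Section~\ref{sec:switch} builds switchboards, and Section~\ref{sec:zone} reroutes through them. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Section~\ref{sec:edge} treats edge capacities, and Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}
Lengths are ignored until Section~\ref{sub:lengths}. Let $G=(V,E)$ have $n\ge4$ vertices, and assume $c(v)\le k$ for all $v$. Put $\ell=\lceil\log_2 kn\rceil\ge2$. From now on, $\poly$ denotes a quantity bounded by a polynomial in $k$ and $\ell$.

A \emph{family} is a multiset of walks. A \emph{visit} is an occurrence of a vertex on one of them. The \emph{size} of a family is its number of visits, and the \emph{load} of $v$ is the number of visits to $v$. A family is \emph{feasible} if all loads are at most $c$; its size is then at most $kn\le2^\ell$. A \emph{routing} consists of one $s_i$--$t_i$ walk for each $i$.

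The \emph{trace} of a routing $\cR$ on $X\subseteq V$ is the family of its maximal subwalks inside $X$, called \emph{pieces}. A routing is an \emph{$X$-modification} of $\cR$ if its trace on $V\setminus X$ is a subfamily of the trace of $\cR$ on $V\setminus X$. Thus pieces outside $X$ may be dropped or handed to another pair, but not changed.

\begin{observation}\label{obs:mod}
Let $\cR'$ be an $X$-modification of $\cR$.
\begin{enumerate}
\item[(a)] On any set disjoint from $X$, the trace of $\cR'$ is a subfamily of the trace of $\cR$. In particular, $\cR'$ is an $X'$-modification of $\cR$ for every $X'\supseteq X$.
\item[(b)] If $\cR$ has $p$ pieces in $X$, then $\cR'$ has at most $p+2k$.
\end{enumerate}
\end{observation}
Part (b) holds because pieces inside and outside $X$ alternate along each walk.

An object is \emph{describable from $X$} if a fixed algorithm outputs it in time $2^{\poly}$, given the instance, the set $X$ and an advice string of $\poly$ bits. The advice may depend on the unknown solution. All objects of a given describable kind can therefore be listed in time $2^{\poly}$. Ties are always broken by a fixed rule.

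Besides Menger's theorem and the integrality of flow polytopes, we use one external result.

\begin{fact}[\cite{Kos,Tho}]\label{fact:minor}
There is a constant $C$ such that every undirected simple graph of average degree at least $Cb^2$ has a $K_b$ minor.
\end{fact}

Our parameters are as follows, where $d(\cdot)$ is the polynomial of Lemma~\ref{lem:switch}. All of them are $\poly$.
\begin{gather*}
r=4k(k\ell+2),\qquad q=9k\ell r,\qquad b=150kq,\qquad d=d(b)\ge b,\qquad h=400\ell d,\\
J=4\ell h^2,\qquad B=3k(2\ell+1)(40h^2+J),\qquad p^*=3k+4000\ell B,\qquad m=2000h(p^*+2B).
\end{gather*}

\section{Disjoint paths, tolls and balls}\label{sec:tolls}
A \emph{toll} on $Y\subseteq V$ is a function $y:Y\to\mathbb Q_{\ge0}$. The \emph{$y$-length} of a path is the sum of $1+y(v)$ over all its vertices, and $\dist_y$ is the resulting distance in $G[Y]$. The \emph{out-ball} of radius $\theta$ around $S\subseteq Y$ is $\{v\in Y:\dist_y(S,v)\le\theta\}$. A vertex $v$ is \emph{critical} for this ball if
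\[
\dist_y(S,v)-1-y(v)\le\theta<\dist_y(S,v).
\]
\emph{In-balls} and their critical vertices are defined by reversing all arcs. Given $Y$, $S$ and $y$, an out-ball or in-ball is determined by its number of vertices.

\begin{lemma}[Ball Lemma]\label{lem:ball}
Let a routing have a feasible trace on $Y$ with $p$ pieces and size at most $N$. Let $y$ be a toll on $Y$ of total at most $z\rho$, let $S,A\subseteq Y$ with $|A|\le\rho$, and put $x=3(N/\rho+kz)$. There is an out-ball $U$ around $S$ of radius less than $\rho$ such that
\begin{enumerate}
\item[(a)] at most $x$ visits, and at most $3(1+z)$ vertices of $A$, are critical;
\item[(b)] every strongly connected subgraph of $G[Y]$ that meets $S$ and has no critical vertex lies in $U$;
\item[(c)] the traces on $U$ and on $Y\setminus U$ have at most $p+x$ pieces each.
\end{enumerate}
The same holds for in-balls.
\end{lemma}
\begin{proof}
Choose the radius uniformly from $[0,\rho)$. A vertex $v$ is critical with probability at most $(1+y(v))/\rho$. Loads are at most $k$, so the two counts in (a) have expectations at most $N/\rho+kz$ and $1+z$. By Markov's inequality some radius satisfies (a).

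Every vertex of $S\setminus U$ is critical, and so is the head of every arc from $U$ to $Y\setminus U$. This gives (b). A piece that steps from $U$ to $Y\setminus U$ exactly $j$ times splits into at most $j+1$ pieces on each side. This gives (c).
\end{proof}

Fix $\rho>0$. For $A,A'\subseteq Y$, a \emph{bundle} from $A$ to $A'$ is a multiset of $A$--$A'$ paths in $G[Y]$, each with at most $\rho$ vertices, such that no vertex lies on more than $\ell$ of them. Let $\nu_Y(A,A')$ be the largest number of paths in a bundle. Adding one vertex to $A$ or to $A'$ increases $\nu_Y$ by at most $\ell$.

\begin{lemma}[Toll Lemma]\label{lem:toll}
If $\nu_Y(A,A')<2q$, there is a toll $y$ on $Y$ of total at most $2q\rho$ with $\dist_y(A,A')>\rho$. It can be computed in polynomial time from $Y$, $\rho$ and a list of fewer than $2q$ pairs of vertices.
\end{lemma}
\begin{proof}
Start with $y\equiv\rho/n$. While some $a\in A$ and $a'\in A'$ satisfy $\dist_y(a,a')\le\rho$, record the pair $(a,a')$ and double $y$ along a $y$-shortest $a$--$a'$ path. Each such path has at most $\rho$ vertices and raises the total toll by at most $\rho$. A vertex already used $j$ times has toll $2^j\rho/n$, so it can be used again only if $2^j<n$. Hence the paths form a bundle, and the process stops after fewer than $2q$ steps. The recorded pairs determine $y$.
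\end{proof}

The sets $A$ and $A'$ play no part in the description of $y$. This will let us cut away an unknown stretch of the solution.

\section{A balanced cut or a small linked subgraph}\label{sec:dich}

\paragraph{Notation.} In this section and in Section~\ref{sec:zone}, we fix a set $X$ and a routing $\cR$. The trace of $\cR$ on $X$ is feasible, and has $p\le p^*$ pieces and size $N\ge100m$. Note that $h$, $J+1$ and $m$ are all at most $N\le2^\ell$. Put
\[
\rho=\frac{N}{40k},\qquad \sigma=\lfloor N/m\rfloor .
\]
Number the visits to $X$ consecutively, one walk after another. The \emph{marks} are the visits numbered $\sigma,2\sigma,\dots,m\sigma$. Divide the first $m\sigma\ge0.99N$ visits into $h$ consecutive \emph{blocks} of equal size. Each block contains $m/h$ marks. In statements about subgraphs or distances a mark stands for its vertex, but marks are always counted with multiplicity.

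\begin{definition}
A digraph $H$ with $h$ chosen marks is \emph{$d$-linked} if, for every set $F$ of at most $d$ vertices, some strong component $C(F)$ of $H-F$ contains at least $0.9h$ of the chosen marks.
\end{definition}
Any two of the sets $C(F)$ intersect, and $C(F')\subseteq C(F)$ when $F\subseteq F'$.

We need the following standard expansion argument, proved in the Appendix.

\begin{lemma}\label{lem:exp}
Let $y$ be a toll on $X$. Suppose that $\dist_y(A,A')\le\rho_0$ for all sets $A,A'$ of at least $m/1000$ marks each. Then at most $0.004m^2$ ordered pairs of marks are at distance more than $(2\ell+1)\rho_0$.
\end{lemma}

\begin{lemma}[Dichotomy]\label{lem:dich}
One of the following is describable from $X$:
\begin{enumerate}
\item[(i)] a set $U\subseteq X$ such that the traces on $U$ and on $X\setminus U$ each have at most $p+B$ pieces and size at most $(1-\frac1{4000})N$;
\item[(ii)] a $d$-linked subgraph $H$ of $G[X]$ with at most $\rho$ vertices, having one chosen mark from each block.
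\end{enumerate}
\end{lemma}
\begin{proof}
Put $R=\rho/h^2\ge1$ and $y_0\equiv R/n$ on $X$. For $j=0,\dots,J-1$ do the following. For each ordered pair $(a,a')$ of marks with $\dist_{y_j}(a,a')\le R$, let $Q_j(a,a')$ be a $y_j$-shortest path. Let $\mu_j(v)$ be the number of these paths through $v$, divided by $m^2$. Set
\[
y_{j+1}(v)=y_j(v)\,(1+\mu_j(v)).
\]
All of this is computable from $N$ and the list of marks. Each round raises the total toll by at most $R$, so $y_j$ has total at most $(j+1)R$. Since $1+\mu\ge2^\mu$ for $0\le\mu\le1$, comparing $y_J(v)$ with $y_0(v)$ gives
\begin{equation}\label{eq:load}
\sum_{j<J}\mu_j(v)\le\log_2\bigl(n(J+1)\bigr)\le2\ell .
\end{equation}

\emph{Case 1: in some round $j$, more than $0.004m^2$ pairs get no path.} Put $\rho_0=R/(2\ell+1)$. By Lemma~\ref{lem:exp} there are sets $A,A'$ of at least $m/1000$ marks with $\dist_{y_j}(A,A')>\rho_0$. Apply the Ball Lemma around $A$, with radius bound $\rho_0$ and $z=J(2\ell+1)$, so that $x=B$. The ball $U$ misses $A'$. It contains all but $B$ marks of $A$, because those outside it are critical.

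Each of $U$ and $X\setminus U$ thus has at least $m/1000-B$ marks and at most $p+B$ pieces. A piece with $i$ marks has at least $(i-1)\sigma$ visits. So each side has at least $\sigma(m/1000-p-2B)\ge\sigma m/2000\ge N/4000$ visits. This is (i).

\emph{Case 2: otherwise.} Choose a mark $a_i$ uniformly from each block $i$. For each ordered pair $i\ne i'$, choose a round $j$ uniformly and put $Q_{ii'}=Q_j(a_i,a_{i'})$ if that path is defined. All choices are independent. Let $H$ be the union of the chosen marks and paths. It has at most $h^2R=\rho$ vertices.

The expected number of undefined $Q_{ii'}$ is at most $0.004h^2$. So with probability at least $4/5$ there are at most $0.02h^2$ of them.

By \eqref{eq:load}, the expected number of paths $Q_{ii'}$ through a vertex $v$ is at most $2\ell h^2/J=1/2$. Partition the ordered pairs $(i,i')$ into at most $2h$ matchings. The paths of one matching are independent, so $v$ lies on $4\ell$ or more of them with probability at most $2^{-4\ell}$. There are at most $2nh\le2^{2\ell+1}$ choices of a vertex and a matching. So with probability at least $7/8$, every vertex lies on at most $8\ell h$ paths.

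Fix an outcome with both properties. A set $F$ of at most $d$ vertices meets at most $8\ell hd=0.02h^2$ paths. Hence, for at least $h^2-h-0.08h^2>0.9h^2$ ordered pairs $(i,i')$, both $Q_{ii'}$ and $Q_{i'i}$ exist and avoid $F$. For these pairs, $a_i$ and $a_{i'}$ lie in one strong component of $H-F$. If every component had at most $0.9h$ chosen marks, there would be at most $0.9h^2$ such pairs. So $H$ is $d$-linked, which is (ii).
\end{proof}

\section{Switchboards in linked digraphs}\label{sec:switch}

\begin{definition}
A \emph{switchboard} of order $b$ in a linked digraph $H$ consists of vertex sets $K_i$ and $K_{ij}$, called \emph{parts} and labelled by the subsets of $[b]$ of size one and two, together with \emph{pins} $z_i\in K_i$ and vertex sets $L_i$, called \emph{sleeves}, such that
\begin{enumerate}
\item[(S1)] every vertex lies in at most two parts and at most two sleeves;
\item[(S2)] $H[K_i]$ and $H[K_i\cup K_{ij}\cup K_j]$ are strongly connected for all $i\ne j$;
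\item[(S3)] $z_i\in C(F)$ whenever $|F|\le b$ and $F$ misses $L_i$.
\end{enumerate}
The parts $K_{ij}$ may be empty.
\end{definition}

\begin{lemma}[Switchboard Lemma]\label{lem:switch}
There is a polynomial $d(b)\ge b$ such that every $d(b)$-linked digraph $H$ on at most $n$ vertices has a switchboard of order $b$. One can be found in time $n^{b^{O(1)}}$.
\end{lemma}
\begin{proof}
Deleting indices from a switchboard leaves a switchboard, so we may assume that $b$ exceeds a suitable constant. Put $\delta=b^{-33}$, $u=b^{236}$ and $d=6bu(u+1)$.

\emph{Pins.} Call the sets $C(F)$ with $|F|\le d$ \emph{giants}. We first find a path $T$ that meets every giant. Maintain a path that meets some giant $C$ only in its last vertex. If it misses a giant $C'$, extend it inside $C$ until it first reaches $C'$. The new path meets $C'$ only in its last vertex, so we can continue.

For a vertex set $A$, let $\ord(A)$ be the least size of a set that meets all giants meeting $A$. This function is subadditive, is at most $1$ on single vertices, and exceeds $d$ on $T$. So we can cut off greedily $6bu$ consecutive subpaths of $T$, each with $\ord$ equal to $u+1$. Each of them meets $C(F)$ whenever $|F|\le u$. Indeed, it meets a giant that avoids $F$, and this giant lies inside $C(F)$.

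Pair up consecutive subpaths. Call the union of a pair a sleeve, and the first vertex of its second subpath a pin. We get $3bu$ pins with disjoint sleeves. If $|F|\le u$ and $F$ misses a sleeve, then its pin reaches $C(F)$ and is reached from $C(F)$ in $H-F$, so it lies in $C(F)$. This will give (S3). With Menger's theorem it also shows that any $u$ pins are joined to any other $u$ pins by a \emph{linkage}, that is, by $u$ disjoint paths.

Split the pins, in their order along $T$, into groups $I_1,M_1,O_1,\dots,I_b,M_b,O_b$ of size $u$. Fix $b^2$ linkages: one from $O_i$ to $I_i$ for each $i$, and one from $M_i$ to $M_j$ for all $i\ne j$.

\emph{The sparse case.} Suppose that any two of these linkages have at most $u^2/b^4$ intersecting pairs of paths. Pick one path at random from each linkage. With positive probability the picked paths are pairwise disjoint, so fix such a choice. Let $K_i$ consist of the path picked from $O_i$ to $I_i$, together with the subpath of $T$ that leads from its end back to its start. This is a closed walk through all of $M_i$; let $z_i$ be any pin of $M_i$. Let $K_{ij}$ consist of the two paths picked between $M_i$ and $M_j$. A vertex lies on at most one picked path and at most one of the subpaths of $T$, so we have a switchboard.

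\emph{The dense case.} Otherwise two of the linkages, $\cP$ and $\cQ$, have more than $u^2/b^4$ intersecting pairs. Let $\cP'$ be a linkage from the end group of $\cP$ to its start group, and define $\cQ'$ likewise. We define two families $\cA,\cB$ of $2u$ paths each, a number $\gamma$, and a notion of \emph{conflict}.
\begin{enumerate}
\item[(a)] If $\cP$ and $\cP'$ have more than $\delta u^2$ intersecting pairs, put $\cA=\cB=\cP\cup\cP'$ and $\gamma=\delta/4$. Two paths conflict if they are equal. Proceed symmetrically if this holds for $\cQ$ and $\cQ'$.
\item[(b)] If neither holds, put $\cA=\cP\cup\cP'$, $\cB=\cQ\cup\cQ'$ and $\gamma=b^{-4}/4$. Two paths, possibly equal, conflict if they intersect and are both in $\cA$ or both in $\cB$.
\end{enumerate}
In both cases the set $\Gamma\subseteq\cA\times\cB$ of intersecting pairs has size at least $4\gamma u^2$. Among any three paths through one vertex, two conflict. The number $\chi$ of ordered conflicting pairs is at most $2u$ in (a), and at most $4u+4\delta u^2$ in (b).

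For a path $P$ of $\cA$ or $\cB$, let $\pi P$ be the path of the same family that starts where $P$ ends. Then $(P,Q)\mapsto(\pi P,\pi^{-1}Q)$ permutes $\cA\times\cB$. For $(P,Q)\in\Gamma$, let $a,a'\ge1$ be the first times at which its forward and its backward orbit return to $\Gamma$. Summed over $\Gamma$, each of $a$ and $a'$ totals at most $|\cA\times\cB|=4u^2$. So the set $\Gamma'\subseteq\Gamma$ of pairs with $a+a'\le4/\gamma$ has size at least $2\gamma u^2$.

Let $(P,Q)\in\Gamma'$. Then $\pi^aP$ meets $\pi^{-a}Q$, and $\pi^{a'}Q$ meets $\pi^{-a'}P$. Following
\[
\pi^{-a'}P,\ \dots,\ P,\ \dots,\ \pi^aP,\quad \pi^{-a}Q,\ \dots,\ Q,\ \dots,\ \pi^{a'}Q,
\]
and switching at the two meeting points, gives a closed walk that contains all of $P$ and all of $Q$.

Draw $g=1+\lceil128Cb^2/\gamma\rceil$ pairs $(P_i,Q_i)$ independently and uniformly from $\Gamma'$, and consider their closed walks. View $\Gamma'$ as a bipartite graph with $e$ edges on $4u$ vertices. At least $e/2$ of its edges have both ends of degree at least $e/(8u)$. For $i\ne j$, each such edge equals $(P_i,Q_j)$ with probability at least $1/(64u^2)$. So walks $i$ and $j$ intersect with probability at least $e/(128u^2)\ge\gamma/64$. Hence, with probability at least $\gamma/128$, the intersection graph of the walks has edge density at least $\gamma/128$. Its average degree is then at least $Cb^2$.

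Walk $i$ uses only the paths $\pi^jP_i$ and $\pi^jQ_i$ with $|j|\le4/\gamma$. There are at most $18/\gamma$ of these, and each equals any given path with probability at most $2u/e\le1/(\gamma u)$. So two different walks use conflicting paths with probability at most
\[
g^2\Bigl(\frac{18}{\gamma}\Bigr)^2\frac{\chi}{\gamma^2u^2}=\gamma\cdot O\Bigl(\frac{b^4\chi}{\gamma^7u^2}\Bigr)=\gamma\cdot O(1/b)<\frac{\gamma}{128},
\]
in both (a) and (b).

Some outcome therefore has average degree at least $Cb^2$ and no conflict between different walks. Every vertex then lies on at most two walks. By Fact~\ref{fact:minor} the intersection graph has a $K_b$ minor. Let $K_i$ be the union of the walks in its $i$th branch set, and put $K_{ij}=\emptyset$. The sets $K_i$ are strongly connected and pairwise intersecting. Each contains a pin, which we take as $z_i$, with its sleeve as $L_i$. A pin lies in at most two sets $K_i$, so (S1) holds.

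Finally, the giants can be listed in time $n^{O(d)}$. The function $\ord$, the random choices and the minor can all be handled by exhaustive search.
\end{proof}

\section{Rerouting through a switchboard}\label{sec:zone}

\paragraph{Notation.} Assume outcome (ii) of Lemma~\ref{lem:dich}, and fix the switchboard of order $b$ that Lemma~\ref{lem:switch} computes in $H$. Let $|D|\le b$. An index $i$ is \emph{$D$-alive} if $D$ misses $L_i$ and every part whose label contains $i$. By (S1), all but $6|D|$ indices are $D$-alive. By (S2) and (S3), a part whose label consists of $D$-alive indices lies in $C(D)$. Let $S(D)$ be the set of pins of $D$-alive indices.

Let $C(D)\subseteq Y\subseteq X$. For $A\subseteq Y$ put
\[
\In(A)=\nu_Y(A,S(D)),\qquad \Out(A)=\nu_Y(S(D),A).
\]
Consider a walk of $\cR$ that meets $Y$, and let $v_1,\dots,v_w$ be its visits to $Y$ in order. Let $\alpha$ be the least index with $\In(\{v_1,\dots,v_\alpha\})\ge q$, or $\alpha=w$ if there is none. Let $\beta$ be the greatest index with $\Out(\{v_\beta,\dots,v_w\})\ge q$, or $\beta=1$ if there is none. The \emph{head} of the walk is its initial part up to $v_\alpha$, and its \emph{tail} is its final part from $v_\beta$. Since one vertex contributes at most $\ell\le q$ paths to a bundle, we always have
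\begin{equation}\label{eq:few}
\In(\{v_1,\dots,v_\alpha\})<2q,\qquad \Out(\{v_\beta,\dots,v_w\})<2q .
\end{equation}
The walk is \emph{attached} if $\alpha<\beta$. Both values in \eqref{eq:few} are then at least $q$, and we call the visits strictly between $v_\alpha$ and $v_\beta$ the \emph{middle} of the walk.

\subsection{Cutting out the zone}

\begin{lemma}[Zone Lemma]\label{lem:zone}
There are a set $D$ with $|D|\le18kq$ and a chain $X=Y_0\supseteq Y_1\supseteq\dots\supseteq Y_{2k}=Y$, describable from $X$, such that
\begin{enumerate}
\item[(a)] $C(D)\subseteq Y$, and every walk that meets $Y$ is attached;
\item[(b)] the traces on $Y$ and on each $Y_{i-1}\setminus Y_i$ have at most $p+B$ pieces.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $Y=X$ and $D=\emptyset$. We first show how to remove from $Y$ a set $A$ with $\In(A)<2q$; the case $\Out(A)<2q$ is symmetric.

The Toll Lemma gives a toll of total at most $2q\rho$ under which $A$ is at distance more than $\rho$ from reaching $S(D)$. Apply the Ball Lemma with $z=2q$ and the set $V(H)\cap Y$ to get an in-ball $U$ around $S(D)$. It misses $A$. Let $D'$ be $D$ together with the critical vertices of $H$, of which there are at most $3(1+2q)\le9q$. Some index is $D'$-alive, because $6\cdot18kq<b$. So $C(D')$ is a strongly connected subset of $Y$ that meets $S(D)$ and has no critical vertex. Hence $C(D')\subseteq U$, and we replace $(Y,D)$ by $(U,D')$. This step does not increase $\In$ or $\Out$ on subsets of $U$.

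If a walk meets $Y$ and is not attached, its head and tail together contain all its visits to $Y$. By \eqref{eq:few}, two such steps remove it from $Y$ entirely. So (a) holds after at most $2k$ steps, and we pad the chain by repeating its last set.

Each step adds at most $3(40k+2kq)$ pieces, and $2k\cdot3(40k+2kq)\le B$. This gives (b). A step is described by its direction, the set of alive indices, the list from the Toll Lemma and the size of the ball.
\end{proof}

We call $Y$ the \emph{zone}. From now on $Y$ and $D$ are fixed, and ``alive'' means $D$-alive.

\begin{lemma}\label{lem:gain}
At most $0.13N$ of the visits to $X$ lie outside the middles.
\end{lemma}
\begin{proof}
Disjoint paths in $H[C(D)]$ form a bundle. So by \eqref{eq:few} and Menger's theorem, fewer than $2q$ vertices meet all paths in $H[C(D)]$ from a given head to $S(D)$. The same holds for the paths from $S(D)$ to a given tail. Add all these separators to $D$, obtaining $D^+$ with $|D^+|\le22kq$.

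Some index is $D^+$-alive, so $C(D^+)$ meets $S(D)$. As $C(D^+)$ is a strongly connected subset of $C(D)$ that avoids the separators, it meets no head and no tail. It lies in $Y$, so each of the at least $0.9h$ chosen marks in it belongs to a middle.

The middles give at most $k$ intervals in our numbering of the visits to $X$. An interval with $j$ chosen marks contains at least $j-2$ whole blocks. So the middles contain at least $0.9h-2k\ge0.88h$ blocks, and hence at least $0.88\cdot0.99N\ge0.87N$ visits to $X$.
\end{proof}

\subsection{Replacing the solution by two flows}

\begin{lemma}[Rerouting Lemma]\label{lem:reroute}
There is a $Y$-modification $\cR'$ of $\cR$ with at most $N/2$ visits to $X$, whose trace on $Y$ has load at most $c+1$ and is describable from $X$.
\end{lemma}
\begin{proof}
Let $\kappa$ be the number of walks that meet $Y$. Then $1\le\kappa\le k$, since $C(D)$ contains marks. The other walks are left unchanged. Let $N_Y$ be the number of visits to $Y$ made by heads and tails.

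\emph{Step 1: Legs.} Fix a bundle of $q$ paths from each head to $S(D)$, and one from $S(D)$ to each tail. We select $r$ paths from each bundle, one at a time, and declare some indices \emph{taken} as we go. A part is \emph{free} if all indices in its label are alive and not taken. Each selection takes at most four indices, so at most $8kr$ are taken in this process.

Consider the bundle of a head. At most $8kr\ell$ of its paths end at pins of taken indices, and $q\ge8kr\ell+r$. So some path not yet selected meets a free part. Cut it at its first vertex $v$ that lies in a free part, and call the result a \emph{leg}. Choose a free part containing $v$, and call the indices of its label \emph{private} to this leg. Then take all indices in the labels of the at most two parts containing $v$. Treat tails in the same way with arcs reversed. Different legs have different private indices, and at the end no leg meets a free part.

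\emph{Step 2: The core.} The visits $v_1,\dots,v_{\alpha-1}$ of a head cannot meet $q$ parts with pairwise disjoint alive labels. Otherwise (S2) would lead from each of them to a pin, using only parts labelled by subsets of its label. By (S1) these $q$ paths would form a bundle, contrary to the choice of $\alpha$. Take the indices of a maximal set of such labels, and those of the parts containing $v_\alpha$. These are at most $2q+2$ indices, and now the head meets no free part. Do this for all heads and tails.

At least $b-108kq-8kr-2k(2q+2)\ge2k$ alive indices are still not taken. Among them choose $\kappa$ \emph{entry} indices and $\kappa$ other \emph{exit} indices. Define three disjoint classes of parts:
\begin{itemize}
\item \emph{core parts}, whose labels consist of entry and exit indices;
\item \emph{in-parts}, whose labels contain a private index of a head leg, and otherwise only such indices or entry indices;
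\item \emph{out-parts}, defined likewise from tail legs and exit indices.
\end{itemize}
Let $\Phi$, $\Phi_{\In}$ and $\Phi_{\Out}$ be their unions. All three lie in $C(D)\subseteq Y$. No head, tail or leg meets $\Phi$.

\emph{Step 3: A linear program.} The \emph{in-network} consists of $G[Y]$, a source, a sink, and a node for each entry index $e$. It has an arc from $v\in Y$ to node $e$ whenever $v$ has an out-neighbour in $K_e$, and an arc of capacity one from node $e$ to the sink. It also has \emph{jumps} of capacity one. There is a jump from the source to $v_1$ for each of the $\kappa$ walks. There is a jump from $v_j$ to $v_{j+1}$ whenever a head leaves $Y$ between these two visits. The \emph{out-network} is the mirror image, built from the tails and the exit indices.

We seek a flow $f_{\In}$ in the in-network and a flow $f_{\Out}$ in the out-network, each of value $\kappa-\frac12$. Writing $f(v)$ for the flow through $v$, we require
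\begin{equation}\label{eq:lp}
\begin{aligned}
&f_{\In}(v)+f_{\Out}(v)\le c(v)&&\text{for }v\in Y,\\
&f_{\In}(v)\le[v\in\Phi_{\In}],\quad f_{\Out}(v)\le[v\in\Phi_{\Out}]&&\text{for }v\in\Phi,
\end{aligned}
\end{equation}
where $[\cdot]$ is $1$ if the condition holds and $0$ otherwise. The \emph{cost} of a flow is $\sum_{v\in Y}f(v)$, and we minimise the sum of the two costs.

We claim that the optimum is at most $N_Y+4k\rho$. Give each head its own entry index $e$. Consider one of its legs, with private label $\lambda$, and let $i\in\lambda$. By (S2), the leg can be continued to a vertex with an out-neighbour in $K_e$, using only $K_{ie}$ and parts labelled by subsets of $\lambda$. These are in-parts, and different legs use different ones. For each of the $r$ legs, send $1/r$ units along the head to the start of the leg, then along the leg and its continuation, and on through node $e$. This is a flow of value $\kappa$. Build a flow in the out-network symmetrically.

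Heads and tails use different visits of a feasible trace, so together they put at most $c(v)$ on $v$, and nothing on $\Phi$. On each side, legs and continuations add at most $(k\ell+2)/r=1/(4k)$, and they meet $\Phi$ only inside $\Phi_{\In}$ or $\Phi_{\Out}$ respectively. Multiply both flows by $1-1/(2\kappa)$. They now have value $\kappa-\frac12$ and satisfy \eqref{eq:lp}, because
\[
\Bigl(c(v)+\frac1{2k}\Bigr)\Bigl(1-\frac1{2\kappa}\Bigr)\le c(v).
\]
Every leg and every continuation has at most $\rho$ vertices, so the claim follows.

\emph{Step 4: Rounding.} Let $(f_{\In},f_{\Out})$ be optimal. Give each $v\in Y$ capacity $\lceil f_{\In}(v)\rceil$ in the in-network. Then $f_{\In}$ is a convex combination of integral flows that respect these capacities. Their values are at most $\kappa$ and average $\kappa-\frac12$, so those of value $\kappa$ have total weight at least $\frac12$. Hence a cheapest integral flow of value $\kappa$ costs at most twice as much as $f_{\In}$. Compute one, decompose it into $\kappa$ paths, and discard any cycles. Do the same in the out-network.

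Each of the $\kappa$ walks now has an in-path, which starts with its jump from the source and ends at some entry index $e$. It also has an out-path, which starts at some exit index $e'$ and ends with its jump to the sink. By (S2) we can connect the two by a path inside $K_e\cup K_{ee'}\cup K_{e'}$. Different walks use different core parts. Finally, replace each jump by the piece of $\cR$ outside $Y$ that it stands for, if there is one. Each jump is used at most once, so the result $\cR'$ is a $Y$-modification of $\cR$.

\emph{Step 5: Load, size and description.} A vertex $v\in Y\setminus\Phi$ has load at most $\lceil f_{\In}(v)\rceil+\lceil f_{\Out}(v)\rceil\le c(v)+1$. For $v\in\Phi$, the connecting paths contribute at most the number of core parts containing $v$. By \eqref{eq:lp}, the flows contribute at most the number of in-parts and out-parts containing $v$. So by (S1) the load is at most $2\le c(v)+1$.

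The routing $\cR'$ makes at most $2(N_Y+4k\rho)+k\rho$ visits to $Y$. Outside $Y$ it uses nothing from the middles. By Lemma~\ref{lem:gain}, it makes at most $2\cdot0.13N+9k\rho\le N/2$ visits to $X$.

The trace of $\cR'$ on $Y$ is computed by Steps 3 and 4 from the zone, the switchboard, the role of each index, and the ends of the jumps together with the walks they belong to. By Lemma~\ref{lem:zone}(b) there are at most $p+B+k$ jumps. So the trace is describable from $X$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Proof of Main Theorem: Unit lengths}
A \emph{move} for $X$ is a partition of $X$ into possibly empty sets $Y,X_1,\dots,X_{2k}$, together with a family $\cF$ of $\poly$ walks in $G[Y]$ with load at most $c+1$.

\begin{lemma}[Splitting Lemma]\label{lem:split}
Given $X$, a list of moves with the following property can be computed in time $2^{\poly}$. Suppose that a routing $\cR$ has a feasible trace on $X$ with $p\le p^*$ pieces and size $N\ge100m$. Then there are a listed move $(Y,X_1,\dots,X_{2k},\cF)$ and a $Y$-modification $\cR'$ of $\cR$ such that
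\begin{enumerate}
\item[(a)] $\cR'$ has trace $\cF$ on $Y$ and makes at most $N$ visits to $X$;
\item[(b)] the trace of $\cR'$ on each $X_i$ is feasible, and has at most $p+B$ pieces and size at most $(1-\frac1{4000})N$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i) of Lemma~\ref{lem:dich}, take $X_1=U$, $X_2=X\setminus U$ and $\cR'=\cR$, and leave everything else empty. In case (ii), take the zone $Y$, the sets $X_i=Y_{i-1}\setminus Y_i$ and the routing of Lemma~\ref{lem:reroute}. Then (b) follows from Lemmas~\ref{lem:zone} and~\ref{lem:reroute} and Observation~\ref{obs:mod}(a). In both cases the move is describable from $X$. So we try all advice strings and keep the outputs that are moves.
\end{proof}

A \emph{join} of a family is obtained by discarding some of its walks and concatenating others along arcs of $G$, using each walk at most once. We define classes $\cC_j(X)$ of families in $G[X]$, each family having at most $p^*$ walks.
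\begin{itemize}
\item $\cC_0(X)$ consists of the feasible families of size less than $100m$.
\item For $j\ge1$, $\cC_j(X)$ consists of $\cC_0(X)$ and of the joins of $\cF\cup\cF_1\cup\dots\cup\cF_{2k}$, where $(Y,X_1,\dots,X_{2k},\cF)$ is a listed move for $X$ and $\cF_i\in\cC_{j-1}(X_i)$.
\end{itemize}
Each class is closed under taking subfamilies. The sets of a move are disjoint, so every family in $\cC_j(X)$ has load at most $c+1$.

\begin{lemma}\label{lem:ind}
Suppose that $\cR$ has a feasible trace on $X$ with at most $p^*-2k-jB$ pieces and size $N$, where $(1-\frac1{4000})^jN<100m$. Then some $X$-modification of $\cR$ has a trace on $X$ that belongs to $\cC_j(X)$ and has size at most $N$.
\end{lemma}
\begin{proof}
If $N<100m$, which covers $j=0$, take $\cR$ itself. Otherwise apply the Splitting Lemma, and then apply induction with $j-1$ to $X_1,\dots,X_{2k}$ in turn. By Observation~\ref{obs:mod}(a), modifying one set can only discard pieces in the others. So the hypothesis for each $X_i$ still holds when its turn comes, and the number of visits to $X$ never rises.

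Let $\cF_i\in\cC_{j-1}(X_i)$ be the trace on $X_i$ just after its turn. The final routing is an $X$-modification of $\cR$, and its trace on $X$ is a join of $\cF\cup\cF_1\cup\dots\cup\cF_{2k}$. By Observation~\ref{obs:mod}(b) this trace has at most $p^*$ pieces.
\end{proof}

The \emph{pattern} of a family is the multiset of pairs (first vertex, last vertex) of its walks.

\begin{lemma}\label{lem:dp}
For $j\le4000\ell$, a smallest member of $\cC_j(X)$ with each pattern can be computed in time $2^{\poly}$.
\end{lemma}
\begin{proof}
The class $\cC_0(X)$ can be listed outright. For $j\ge1$ and each listed move, compute the tables for $\cC_{j-1}(X_i)$ recursively. Then try all joins of $\cF$ with one entry from each table, and keep the smallest family for each pattern.

To see that this is correct, consider a smallest join with a given pattern. The classes are closed under subfamilies, so we may assume that it discards no walk of any $\cF_i$. We may then replace each $\cF_i$ by the table entry with the same pattern, without increasing the size.

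Each call makes $2^{\poly}$ recursive calls and does $2^{\poly}$ further work, and the recursion has depth at most $4000\ell$.
\end{proof}

\begin{theorem}\label{thm:unit}
In time $2^{\poly}$ one can either correctly report that there is no feasible routing, or find a routing with load at most $c+1$ that is no larger than any feasible routing.
\end{theorem}
\begin{proof}
Put $j=4000\ell$. Return the smallest member of $\cC_j(V)$ with pattern $\{(s_i,t_i):i\in[k]\}$, and report infeasibility if there is none. A feasible routing has $k=p^*-2k-jB$ pieces in $V$. Its size $N$ satisfies $(1-\frac1{4000})^jN\le e^{-\ell}2^\ell<1$. By Lemma~\ref{lem:ind}, $\cC_j(V)$ then contains a routing of size at most $N$.
\end{proof}

\subsection{Proof of Main Theorem: General lengths}\label{sub:lengths}
Replace each arc of length $w$ by a path with $(kn+1)w$ inner vertices of capacity $k$. The new graph has $(knW)^{O(1)}$ vertices. A choice of $k$ paths of total length $L$ becomes a routing of size between $(kn+1)L$ and $(kn+1)L+kn$.

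Apply Theorem~\ref{thm:unit} and shorten the resulting walks to paths. Their total length $L'$ satisfies $(kn+1)L'\le(kn+1)\OPT+kn$. As $L'$ and $\OPT$ are integers, $L'\le\OPT$. This proves Theorem~\ref{thm:main}.\qed

\begin{corollary}\label{cor:eps}
For nonnegative rational lengths and $0<\varepsilon<1$, the conclusion of Theorem~\ref{thm:main} holds with $(1+\varepsilon)\OPT$ in place of $\OPT$, in time $2^{(k\log(n/\varepsilon))^{O(1)}}$ times a polynomial in the input size.
\end{corollary}
\begin{proof}
Try each value $w^*$ for the largest arc length in an optimal solution, and delete all longer arcs. If $w^*=0$, apply Theorem~\ref{thm:main} directly. Otherwise round the lengths up to multiples of $\varepsilon w^*/(kn)$ and apply it with $W=\lceil kn/\varepsilon\rceil$. For the correct $w^*$, rounding adds at most $\varepsilon w^*\le\varepsilon\OPT$ to the optimum. Return the best solution found.
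\end{proof}

\section{Edge disjoint paths}\label{sec:edge}
\begin{corollary}
Theorem~\ref{thm:main} and Corollary~\ref{cor:eps} also hold when the capacities are on the arcs. They hold in undirected graphs as well, with capacities on vertices or on edges.
\end{corollary}
\begin{proof}
Put a new vertex on each arc, give it the capacity of that arc, and give the old vertices capacity $k$. For vertex capacities in an undirected graph, replace each edge by two opposite arcs. For edge capacities, replace an edge $uv$ by arcs $ux$, $vx$, $xx'$, $x'u$ and $x'v$, where $x$ and $x'$ are new. The vertex $x$ gets the capacity of the edge and the arc $xx'$ gets its length. All other vertices have capacity $k$ and all other arcs have length zero.
\end{proof}

\section{Conclusion and Open Ends}\label{sec:open}
With one extra unit of capacity, the shortest $k$-DPP can be solved at optimal length in all digraphs, in quasi-polynomial time for polylogarithmically many pairs. We made no attempt to reduce the degree of the polynomial in the exponent, and it is very large.

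The main question we leave open is whether polynomial time is possible for fixed $k$. The obstacle in our approach is that both the number of pieces and the description of a region grow with the depth of the recursion. It is also open whether exact optimality can be kept for lengths given in binary. Finally, the flows in a zone may hand a stretch of one path to another pair, so we control only the total length. Can each path be kept within its own length bound?

\appendix
\section{Proof of Lemma~\ref{lem:exp}}
\begin{proof}
Put $s=m/1000$. For a set $A$ of marks, let $A^+$ consist of $A$ and all marks at distance at most $\rho_0$ from $A$. By hypothesis, $|A|\ge s$ implies $|A^+|>m-s$. Let $Z$ be a largest set of marks with $|Z|\le2s$ and $|Z^+|\le2|Z|$; the empty set qualifies. Then $|Z|<s$, since otherwise $m-s<|Z^+|\le4s$.

Take a mark $a\notin Z^+$, and put $A_0=\{a\}$ and $A_{i+1}=A_i^+\setminus Z^+$. If $|A_i|<s$, the maximality of $Z$ gives
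\[
|Z^+|+|A_{i+1}|=|(Z\cup A_i)^+|>2|Z|+2|A_i|,
\]
so $|A_{i+1}|>2|A_i|$. As $m\le2^\ell$, we get $|A_i|\ge s$ for some $i\le\ell$. Every member of $A_i$ equals $a$ or is at distance at most $\ell\rho_0$ from $a$.

So all but $2s$ marks $a$ reach a set of $s$ marks in this way. Symmetrically, all but $2s$ marks $a'$ are reached from such a set. The hypothesis joins the two sets by a path of $y$-length at most $\rho_0$, and hence $\dist_y(a,a')\le(2\ell+1)\rho_0$. At most $4sm=0.004m^2$ ordered pairs are exceptions.
\end{proof}

\end{document}
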